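\documentclass[a4paper]{amsart}

\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{tm}{Theorem}[section]

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Hg}{\mathrm{Hg}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\pure}{\mathrm{pure}}

\begin{document}

\title{The Hodge conjecture for powers of some Mumford 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hodge conjecture for all powers of an Abelian 4-fold of Mumford
type whose quaternion algebra is split by $\sqrt{-1}$ or by $\sqrt{-3}$.
Every totally real cubic field gives infinitely many such families. The
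general Hodge conjecture and the Tate conjecture for these powers follow.
The cycles come from cyclic covers of $\PP^1$ with 8 branch points and from
a web of quadrics in $\PP^3$.
\end{abstract}

\maketitle

\section{Introduction}
There are two classical tests for the Hodge conjecture in families of Abelian
4-folds. One is due to Weil, and the other to Mumford.
\par
For Weil classes, Schoen \cite{Sc1} found cycles on Prym varieties of cyclic
covers. Koike \cite{Ko} showed that such Prym varieties are dense in a family
of 6-folds of Weil type for $\QQ(\sqrt{-1})$. By a different method, Markman
\cite{Ma} proved that Weil classes are algebraic on all 4-folds and on all
split 6-folds. More recently the conjecture was proved for Abelian varieties
of CM type (\cite{O1}, see also \cite{Mi}, and \cite{Li} for powers of CM
4-folds).
\par
These results do not reach the families of Mumford \cite{Mu}. A member $A$
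which is not of CM type has $\mathrm{End}(A) = \ZZ$, but its Hodge group is
only a form of a quotient of $SL_2^3$. The Hodge classes in
$H^4(A \times A, \QQ)$ form a space of dimension $8$, and products of divisors
span a subspace of dimension $6$ (see \cite{MZ} and \cite{BHPS}). Weil classes
on powers of $A$ give nothing more, since they are invariant under $Sp_8$. The
two missing classes appear in the recent problem list \cite[\S 5]{Re}. Galluzzi
\cite{Ga} related $A$ to the Kuga-Satake variety of a K3 surface. A proof that
Kuga-Satake correspondences are algebraic was announced in \cite{O2}, but it
has been withdrawn. As far as we know, there has been no Mumford 4-fold
without CM for which the two classes were known to be algebraic.
\par
In this note, we prove the Hodge conjecture for all powers of $A$ when the
quaternion algebra of the family is split by $\sqrt{-1}$ or by $\sqrt{-3}$.
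This covers every member of infinitely many families for each totally real
cubic field. The other families remain open.
\par
We attach to $A$ an Abelian 6-fold $X$ with an action of $K = \QQ(\sqrt{-1})$
or $\QQ(\sqrt{-3})$ of type $(5,1)$, and an elliptic curve $E$ with an action
of $K$. Up to a Tate twist, $H^1(A)$ lies in a Hodge substructure
$W(X) \subset H^5(X \times E^2)$ of level one, and the problem is to show that
$W(X)$ is supported in codimension $2$. As in \cite{Sc1} and \cite{Ko}, we may
assume that $X$ is the Prym variety of a cyclic cover $C$. A quotient of
$C^3 \times E^2$ is then birational to a bundle of quadric surfaces over a
torus. A twist of the discriminant double cover of this bundle is fibred in
surfaces with $p_g = 0$, and the divisors on these surfaces give the cycles.
\par
Several ingredients are old. The 6-fold $X$ is an instance of Shimura's
``mod\`eles \'etranges'' \cite[\S 6]{D1}. That exterior powers of the standard
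representation of $SU(n,1)$ give Abelian varieties is due to Satake \cite{Sa},
and the twist by $E$ is a half twist in the sense of van Geemen \cite{vG}.
Schoen \cite{Sc2} used covers of projective spaces branched along hyperplanes
to prove the general Hodge conjecture for certain top exterior powers. Our
proof does not use \cite{Ma}, \cite{O1} or \cite{O2}.

\section{Mumford 4-folds and Abelian 6-folds of type $(5,1)$}
In this section, we state the main theorem and reduce it to a theorem on
6-folds. Varieties are over $\CC$, and cohomology has rational coefficients.
For a smooth variety $Y$, let $N^cH^i(Y)$ be the space of classes which vanish
outside a closed algebraic subset of codimension $\geq c$. For projective $Y$,
the general Hodge conjecture says that a Hodge substructure of $H^i(Y)$ lies
in $N^cH^i(Y)$ if all of its types $(p,q)$ satisfy $p, q \geq c$. We let
$z \in U(1)$ act on $H^{p,q}$ by $z^{p-q}$.
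\par
We begin with the construction in \cite[\S 4]{Mu}. Let $F$ be a totally real
cubic field, and let $B$ be a quaternion algebra over $F$ such that
\[
B \otimes_{\QQ} \RR \cong M_2(\RR) \times \mathbb{H} \times \mathbb{H}, \qquad
\Cor_{F/\QQ}(B) \cong M_8(\QQ).
\]
The elements of reduced norm $1$ form an algebraic group $B^1$ over $\QQ$, with
$B^1(\RR) \cong SL_2(\RR) \times SU(2) \times SU(2)$. The corestriction gives a
representation of $B^1$ on $M = \QQ^8$, and $M_{\CC}$ is the tensor product of
the three standard representations of $B^1(\CC) \cong SL_2(\CC)^3$. An
embedding $h : U(1) \rightarrow SL_2(\RR)$ into the first factor makes $M$ a
polarizable Hodge structure of weight $1$. An Abelian 4-fold $A$ is
\emph{of Mumford type} for $(F,B)$ if $H^1(A) \cong (M,h)$ for some $h$.
Our main result is the following.

\begin{tm} \label{main}
Let $A$ be an Abelian $4$-fold of Mumford type for $(F,B)$. Assume that $B$ is
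split by $F(\sqrt{-1})$ or by $F(\sqrt{-3})$. Then every Hodge class on $A^n$
is algebraic, for every $n \geq 1$.
\end{tm}

\begin{cor} \label{ghc}
For such $A$, the general Hodge conjecture holds for every $A^n$.
\end{cor}

\begin{cor} \label{tate}
Let $A_0$ be a model of such $A$ over a finitely generated subfield of $\CC$.
Then the Tate conjecture holds for every $A_0^n$, in every codimension and for
every prime $\ell$.
\end{cor}

\begin{rem}
Let $F$ be arbitrary. By Chebotarev's theorem, infinitely many primes
$p \equiv 3 \bmod 4$ split completely in $F$. Take a finite set of them,
possibly empty. Let $B$ be ramified exactly at two real places and at two of
the three places over each chosen $p$. Then $\Cor_{F/\QQ}(B)$ is split, and
$F(\sqrt{-1})$ splits $B$. So the theorem applies to infinitely many $B$ for
each $F$. It does not apply, for example, if $B$ is ramified over a prime
$p \equiv 1 \bmod 12$.
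\end{rem}

From now on $K = \QQ(\sqrt{-d}) \subset \CC$ with $d = 1$ or $3$. For a
$K$-vector space $V$ we write $V \otimes_{\QQ} \CC = V_+ \oplus V_-$, where $K$
acts on $V_+$ through the given embedding and on $V_-$ through its conjugate.
Let $X$ be a polarized Abelian variety with an embedding
$K \rightarrow \mathrm{End}^0(X)$, such that the Rosati involution induces
complex conjugation on $K$. Put $V = H^1(X)$. We say that $X$ is
\emph{of type $(a,b)$} if $\dim V_+^{1,0} = a$ and $\dim V_+^{0,1} = b$. The
polarization form on $V$ is $\Tr_{K/\QQ}(\sqrt{-d}\, H)$ for a unique Hermitian
form $H$. The summands $V_+^{1,0}$ and $V_+^{0,1}$ of $V_+ = V \otimes_K \CC$
are orthogonal for $H$. We fix the sign convention so that $H$ is positive on
the first and negative on the second. The \emph{discriminant} is
$\delta = \det H \in \QQ^*/\Nm(K^*)$.
\par
Conversely, a Hermitian space $(V,H)$ of signature $(5,1)$ and a negative line
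in $V_+$ determine a 6-fold of type $(5,1)$ up to isogeny. The negative lines
form a ball $\BB$ of dimension $5$. By Landherr's theorem \cite{La}, a Hermitian
space over $K$ is determined by its signature and its discriminant.
\par
Let $E$ be an elliptic curve of type $(1,0)$, and put $U = H^1(E)$. For a
6-fold $X$ of type $(5,1)$, we define a rational subspace
\[
W(X) \subset H^3(X) \otimes U \otimes U \subset H^5(X \times E^2)
\]
by
\[
W(X)_{\CC} = (\wedge^3 V_+ \otimes U_- \otimes U_-) \oplus
(\wedge^3 V_- \otimes U_+ \otimes U_+).
\]
The types of $\wedge^3 V_+$ are $(3,0)$ and $(2,1)$, and $U_-$ has type $(0,1)$.
Hence $W(X)$ is a Hodge substructure with types $(3,2)$ and $(2,3)$.

\begin{tm} \label{six}
Let $X$ be an Abelian $6$-fold of type $(5,1)$ for $\QQ(\sqrt{-1})$ or
$\QQ(\sqrt{-3})$, with $\delta = -1$. Then $W(X) \subset N^2H^5(X \times E^2)$.
\end{tm}

This is proved in Sections 3 and 4. To deduce Theorem \ref{main} from it, we
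need two known facts and two lemmas.
\par
(A) Let $Y$ be smooth and projective, and let $D \subset Y$ be closed. Then the
kernel of $H^i(Y) \rightarrow H^i(Y \setminus D)$ is the sum of the images of
the Gysin maps from resolutions of the components of $D$
(\cite[Corollaire 8.2.8]{D3}).
\par
(B) Given finitely many Abelian varieties and smooth projective curves, there
is an algebraic group $G$ over $\QQ$ which acts on $\QQ(1)$ and on the
cohomology of all their products, compatibly with cup products and K\"unneth
decompositions, and which has the following property. For such a product $Y$,
a class in $H^{2p}(Y)(p)$ is algebraic if and only if it is $G$-invariant.
Indeed, homological and numerical equivalence agree on these products
(Lieberman \cite{Lb}) and the K\"unneth projectors are algebraic. So their
motives generate a semisimple Tannakian category (Jannsen \cite{Ja}), and $G$
is its group for the Betti realization (see \cite[Chapters 5 and 6]{An}). In
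particular, a map $H^i(Y) \rightarrow H^{i+2c}(Y')(c)$ is induced by an
algebraic cycle if and only if it is $G$-equivariant.

\begin{lem} \label{crit}
Let $Y$ be smooth and projective, and let $W \subset H^5(Y)$ be a Hodge
substructure with types $(3,2)$ and $(2,3)$. The following are equivalent.
\par
(1). $W \subset N^2H^5(Y)$.
\par
(2). $W$ lies in the image of an algebraic correspondence
$H^1(A') \rightarrow H^5(Y)$ for some Abelian variety $A'$.
\par
(3). For every Abelian variety $A'$, every morphism of Hodge structures
$H^1(A') \rightarrow W(2)$ is induced by an algebraic cycle on $A' \times Y$.
\par \noindent
Moreover, algebraic correspondences $H^5(Y) \rightarrow H^5(Y)$ preserve
$N^2H^5(Y)$.
\end{lem}
\begin{proof}
By (A), the space $N^2H^5(Y)$ is the sum of the images of finitely many Gysin
maps $H^1(D_j) \rightarrow H^5(Y)$, with $D_j$ smooth and projective. So (1)
implies (2), with $A' = \prod \mathrm{Alb}(D_j)$. Polarizable Hodge structures
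are semisimple, and a morphism between the $H^1$ of two Abelian varieties comes
from a homomorphism up to a rational factor. So (2) implies (3). Finally
$W(2) \cong H^1(A')$ for some $A'$. A cycle which induces this isomorphism has
dimension $\dim Y - 2$, and $W$ is supported on its projection to $Y$. So (3)
implies (1). The last assertion follows from the equivalence of (1) and (2).
\end{proof}

Let $G_0 \subset GL(M)$ be the image of $B^1$. Its complex Lie algebra is a sum
$\mathfrak{s}_1 \oplus \mathfrak{s}_2 \oplus \mathfrak{s}_3$ of three copies of
$\mathfrak{sl}_2$, which are permuted transitively by $\mathrm{Aut}(\CC)$. Let
$e_1 \in \mathfrak{s}_1$ be the element which acts on $M^{p,q}$ by $p-q$. We
choose conjugates $e_2 \in \mathfrak{s}_2$ and $e_3 \in \mathfrak{s}_3$ of $e_1$
under $\mathrm{Aut}(\CC)$. The next lemma is well known.

\begin{lem} \label{hg}
The Hodge group $\Hg(A)$ is $G_0$ or a maximal torus of $G_0$.
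\end{lem}
\begin{proof}
The group $\Hg(A) \subset G_0$ is connected, reductive and defined over $\QQ$.
Its complex Lie algebra contains $e_1$, and hence the Cartan subalgebra spanned
by $e_1, e_2, e_3$. So it is a sum of three terms, of which the $j$-th is
$\CC e_j$ or $\mathfrak{s}_j$. By transitivity these have the same dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{six}]
Choose $K$ so that $L = FK$ splits $B$. Then $L$ embeds in $B$, and
\[
B = L \oplus L\mathbf{j}, \qquad \mathbf{j}x = \bar{x}\mathbf{j} \quad (x \in L),
\qquad \mathbf{j}^2 = b \in F^*.
\]
Let $V$ be the space $B$, on which $L$ acts by left multiplication and
$g \in B^1$ acts by right multiplication with $g^{-1}$. The reduced norm
$x\bar{x} - by\bar{y}$ of $x + y\mathbf{j}$ defines a $B^1$-invariant Hermitian
form $H_L$ over $L$. Put $H = \Tr_{L/K} H_L$. The three embeddings of $L$ which
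extend $K \subset \CC$ give an orthogonal decomposition
\[
V_+ = V_1 \oplus V_2 \oplus V_3
\]
with signatures $(1,1)$, $(2,0)$ and $(2,0)$. We have
$B^1(\CC) = \prod SL(V_j)$ and $M_{\CC} \cong V_1 \otimes V_2 \otimes V_3$.
\par
Thus $H$ has signature $(5,1)$. A $\QQ$-basis of $F$ with discriminant $D_F$ is
a $K$-basis of $L$, and it gives $\det H = -\Nm_{F/\QQ}(b) D_F^2$. By the
projection formula, the Brauer class of $\Cor_{F/\QQ}(B)$ is that of the
quaternion algebra $(-d, \Nm_{F/\QQ}(b))$ over $\QQ$. This class is trivial, so
$\Nm_{F/\QQ}(b)$ is a norm from $K$. Therefore $\delta = -1$.
\par
On $V_1$, the element $h(z)$ has eigenvalues $z$ and $z^{-1}$ on two orthogonal
lines, one positive and one negative. If necessary we replace the $L$-structure
of $V$ and the form $H_L$ by their conjugates, so that $z$ belongs to the
positive line. The negative line defines a 6-fold $X$ of type $(5,1)$ with
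$H^1(X) = V$ and $L \subset \mathrm{End}^0(X)$. An element $z \in U(1)$ acts on
$V$ by the product of $h(z)$ and $(1,z,z) \in L \otimes \RR = \CC^3$. It acts on
$U$ by $z \in K \otimes \RR$.
\par
Consider the algebraic group over $\QQ$
\[
R = \{ (\lambda, \kappa) \in L^* \times K^* \ : \
\lambda\bar{\lambda} = \kappa\bar{\kappa} = 1, \ \Nm_{L/K}(\lambda) = \kappa^2 \}.
\]
The group $B^1 \times R$ acts on $V$ through $B^1$ and $\lambda$, on $U$ through
$\kappa$, and on $M$ through $B^1$. The three Hodge structures are given by one
homomorphism $z \mapsto (h(z), (1,z,z), z)$ into $(B^1 \times R)(\RR)$. The
subspace
\[
W_0 = V_1 \otimes V_2 \otimes V_3 \otimes U_- \otimes U_-
\subset \wedge^3 V_+ \otimes U_- \otimes U_- \subset W(X)_{\CC}
\]
is stable under this group, and $R$ acts on it by
$\Nm_{L/K}(\lambda)\kappa^{-2} = 1$. So there is a $(B^1 \times R)$-equivariant
isomorphism $f : M_{\CC} \rightarrow W_0$. It is a complex linear combination of
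rational equivariant maps, and these are morphisms of Hodge structures
$H^1(A) \rightarrow W(X)(2)$. They are algebraic by Theorem \ref{six} and Lemma
\ref{crit}. Hence $f : M_{\CC} \rightarrow W_0(2)$ is also equivariant for the
group $G$ of $A$, $X$ and $E$.
\par
Let $g \in G(\CC)$. It commutes with the endomorphisms of $X$ and $E$, so it
preserves each $V_j$ and the line $U_-$. Therefore it acts on $W_0(2)$ as a
scalar multiple of an element of $\prod SL(V_j)$. Using $f$, we see that
\[
g|_{M_{\CC}} = c\, g_0, \qquad c \in \CC^*, \quad g_0 \in G_0(\CC).
\]
We claim that $g_0 \in \Hg(A)(\CC)$. By Lemma \ref{hg}, we may assume that
$\Hg(A)$ is a maximal torus. Being commutative, $\Hg(A)(\CC)$ lies in its
commutant $\mathrm{End}(A) \otimes \CC$, with which $g$ commutes. A maximal
torus of $G_0$ is its own centralizer, and the claim follows.
\par
Now $g$ multiplies every Hodge class in
$H^{2p}(A^n) = \wedge^{2p}(M^{\oplus n})$ by $c^{2p}$. A polarization is
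algebraic, so $g$ acts on $\QQ(1)$ by $c^{-2}$. Hence all Hodge classes in
$H^{2p}(A^n)(p)$ are $G$-invariant, and they are algebraic by (B).
\end{proof}

\begin{proof}[Proof of Corollary \ref{ghc}]
We use the method of domination (see \cite{Ab}). Let $N \subset H^i(A^n)$ be a
non-zero Hodge substructure whose types satisfy $p, q \geq c$, and put
$s = i - 2c$. The eigenvalues of $e_1$ on $N_{\CC}$ are integers $a$ with
$|a| \leq s$ and $a \equiv s \bmod 2$. Because $N$ is rational, the same is true
for $e_2$ and $e_3$. In both cases of Lemma \ref{hg}, every irreducible
representation of $\Hg(A)_{\CC}$ with such weights occurs in
$M_{\CC}^{\otimes s} = V_1^{\otimes s} \otimes V_2^{\otimes s} \otimes
V_3^{\otimes s}$. So $N(c)$ is the sum of the images of morphisms of Hodge
structures $H^s(A^s) \rightarrow N(c)$. By Theorem \ref{main}, these are induced
by cycles of dimension $4n - c$ on $A^s \times A^n$, and $N$ is supported on
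their projections to $A^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tate}]
It is enough to know that Tate classes on $A_0^n$ are $\QQ_{\ell}$-linear
combinations of Hodge classes. If $A$ is of CM type, this is due to Pohlmann
\cite{Po}. Otherwise $\Hg(A) = G_0$ and $\mathrm{End}(A) = \ZZ$. The identity
component of the Zariski closure of the Galois image lies in
$\mathbb{G}_m \cdot G_0$ by Deligne \cite{D4}, and it is reductive and
absolutely irreducible by Faltings \cite{Fa}. Over $\overline{\QQ}_{\ell}$, its
derived Lie algebra therefore maps onto each of the three factors
$\mathfrak{sl}_2$. No two of these maps have the same kernel, since the tensor
square of the standard representation of $\mathfrak{sl}_2$ is reducible. So the
group contains $G_0$, and Tate classes are $G_0$-invariant.
\end{proof}

\section{The Prym construction of 6-folds of type $(5,1)$}
In this section, we reduce Theorem \ref{six} to a statement on products of
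curves. Put $m = 4$ if $d = 1$ and $m = 6$ if $d = 3$, and write $m = 2r$. If
the group $\mu_m$ acts on a rational vector space, the eigenspaces of the two
faithful characters span a rational subspace. We call it the \emph{faithful
part}. It is a vector space over $K = \QQ(\mu_m)$.
\par
Let $q_1, \dots, q_4 \in \CC[t]$ be monic quadratic polynomials whose product
$q$ has 8 distinct roots. We consider the smooth projective curves
\[
C : \ y^m = q_1(t) q_2(t) \bigl(q_3(t) q_4(t)\bigr)^{r-1}, \qquad
E : \ v^m = x(1-x)^{r-1},
\]
on which $\mu_m$ acts by multiplying $y$ and $v$. The cover
$C \rightarrow \PP^1$ is unramified over $\infty$. Its local monodromies in
$\ZZ/m\ZZ$ are $1$ at four points and $r-1$ at four points. The cover
$E \rightarrow \PP^1$ has local monodromies $(1, r-1, r)$. So $E$ has genus
$1$, and the holomorphic form $v\,dx/(x(1-x))$ shows that it is of type $(1,0)$.
Let $P$ be the Prym variety of $C$, that is, the isogeny factor of $J(C)$ for
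which $H^1(P)$ is the faithful part of $H^1(C)$. It is polarized by the cup
product.

\begin{lem} \label{disc}
The Prym variety $P$ is of type $(5,1)$, and $\delta = -1$.
\end{lem}
\begin{proof}
Take disjoint discs $D_1, D_2, D_3 \subset \PP^1$, each of which contains
exactly one root of $q_1q_2$ and one root of $q_3q_4$. Enlarge $D_1$ to a disc
$D_1'$ containing the last root of $q_1q_2$, and $D_2$ to a disc $D_2'$
containing the last root of $q_3q_4$, so that $D_1', D_2', D_3$ are disjoint.
The monodromies along the five boundary circles are $r, r, r, r+1, 2r-1$. None
of them is zero. So the cohomology of the preimage $\Sigma \subset C$ of these
circles has no faithful part, and $H^1(P)$ is the faithful part of
$H^1_c(C \setminus \Sigma)$.
\par
The circles cut $\PP^1$ into six regions. If we regard their ends as points,
each region is a sphere with three branch points. For $D_1$, $D_2$, $D_3$,
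$D_1' \setminus D_1$ and $D_2' \setminus D_2$, the monodromies are $1, r-1, r$
in some order. For the outer region they are $r+1, 2r-1, r$, which are the
negatives of these modulo $m$. Hence $H^1(P)$ is the orthogonal sum of five
copies of $H^1(E)$ and one copy of $H^1(E)$ with the conjugate action of $K$.
Conjugating the action changes the sign of the Hermitian form. So
$H \cong \mathrm{diag}(c,c,c,c,c,-c)$ for a positive rational number $c$.
\end{proof}

\begin{lem} \label{dom}
As the branch points move, the periods of $P$ fill a non-empty open subset of
the ball $\BB$.
\end{lem}
\begin{proof}
The forms $dt/y$ and $t^j y\,dt/q$ $(0 \leq j \leq 4)$ are holomorphic on $C$,
and they give bases of $V_-^{1,0}$ and $V_+^{1,0}$ for $V = H^1(P)$. The
codifferential of the period map on the moduli space of 8 points in $\PP^1$ is,
up to a non-zero constant, the multiplication
\[
V_-^{1,0} \otimes V_+^{1,0} \longrightarrow
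H^0\bigl(\PP^1, \omega_{\PP^1}^{\otimes 2}(\{q = 0\})\bigr).
\]
The products $t^j (dt)^2/q$ form a basis of the target, so the period map is a
local isomorphism. (This is a special case of \cite[Proposition 3.9]{DM}.)
\end{proof}

We identify $\wedge^3 H^1(P)$ with a space of alternating tensors in
$H^1(C)^{\otimes 3}$. Then $W(P)$ corresponds to a subspace
\[
W(C) \subset H^1(C)^{\otimes 3} \otimes H^1(E)^{\otimes 2}
\subset H^5(C^3 \times E^2).
\]
The next section is devoted to the following proposition.

\begin{prop} \label{curve}
We have $W(C) \subset N^2H^5(C^3 \times E^2)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{six}, assuming Proposition \ref{curve}]
By (B), condition (3) of Lemma \ref{crit} is preserved by the $G$-equivariant
isomorphism of Hodge structures $W(C) \cong W(P)$. So the theorem holds for $P$.
It is also invariant under $K$-linear isogenies of $X$ and $E$.
\par
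Fix a Hermitian space of signature $(5,1)$ with $\delta = -1$ and a lattice in
it. The quotient $S$ of $\BB$ by a sufficiently small congruence subgroup is a
smooth connected quasi-projective variety, and it carries a universal Abelian
scheme $\mathcal{X}$. By Landherr's theorem, every $X$ in Theorem \ref{six} is
$K$-linearly isogenous to a fiber $\mathcal{X}_s$. The spaces
$W(\mathcal{X}_s)(2)$ form a polarizable variation of Hodge structures of types
$(1,0)$ and $(0,1)$, which contains a lattice. So there is an Abelian scheme
$\mathcal{A}$ over $S$ with a flat family of isomorphisms
$\theta_s : H^1(\mathcal{A}_s) \rightarrow W(\mathcal{X}_s)(2)$
(\cite[4.4.3]{D2}).
\par
The relative Hilbert scheme of $\mathcal{A} \times_S \mathcal{X} \times E^2$ has
countably many components, and each is proper over $S$. Hence the set of $s$
for which $\theta_s$ is algebraic is a countable union of closed algebraic
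subsets. By Lemmas \ref{crit}, \ref{disc} and \ref{dom}, it contains a non-empty
set which is open in the classical topology. By Baire's theorem it is all of
$S$, and we conclude by Lemma \ref{crit}.
\end{proof}

\section{A web of quadrics in $\PP^3$ and an involution}
In this section we construct a quadric bundle $Z$ with an involution, and we
show that its anti-invariant pure classes of degree $5$ are supported in
codimension $2$. Then we compare $Z$ with $C^3 \times E^2$.
\par
For a smooth quasi-projective variety $Y$, let $H^i_{\pure}(Y)$ be the part of
$H^i(Y)$ of weight $i$. It is the image of $H^i(\bar{Y})$ for any smooth
compactification $\bar{Y}$ (\cite[Corollaire 3.2.17]{D2}). In particular it
contains the image of $H^i_c(Y)$, and it maps onto $H^i_{\pure}(Y_0)$ for every
dense open subset $Y_0$. We call a variety \emph{small} if it has a smooth dense
open subset $Y_0$ with $H^3_{\pure}(Y_0) = 0$. This is a birational property,
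and for smooth projective $Y$ it means $H^3(Y) = N^1H^3(Y)$. If
$Y' \dashrightarrow Y$ is dominant and generically finite and $Y'$ is small,
then $Y$ is small, because pull-back by a finite \'etale cover is injective.

\begin{lem} \label{small}
(1). For any surface $S$, the product $S \times \PP^2$ is small.
\par
(2). Let $Y$ be an irreducible $3$-fold with a dominant map to a curve. If the
components of a general fiber have $p_g = 0$, then $Y$ is small.
\end{lem}
\begin{proof}
For (1), note that $H^3(S_0 \times \CC^2) = 0$ for a smooth affine surface $S_0$.
\par
For (2), we may assume that $f : Y \rightarrow \Gamma$ is smooth and projective
with connected fibers, where $\Gamma$ is a smooth affine curve. The variation
$R^2f_*\QQ$ is of type $(1,1)$, so its monodromy is finite. After a finite base
change it is constant. By the global invariant cycle theorem \cite[4.1.1]{D2}
and the Lefschetz theorem on $(1,1)$-classes, there are divisors
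$D_1, \dots, D_k$ on $Y$ whose classes span $H^2$ of each fiber. We may assume
that $D_1$ is relatively ample. In the exact sequence
\[
0 \longrightarrow H^1(\Gamma, R^2f_*\QQ) \longrightarrow H^3(Y)
\longrightarrow H^0(\Gamma, R^3f_*\QQ) \longrightarrow 0,
\]
the first term is $\sum_j [D_j] \cdot f^*H^1(\Gamma)$. The space
$[D_1] \cdot H^1(Y)$ maps onto the last term, by the hard Lefschetz theorem on
the fibers. So all of $H^3(Y)$ vanishes on the complement of the $D_j$.
\end{proof}

Let $Q_1, \dots, Q_4$ be quadratic forms of rank $2$ in four variables, without
common zero in $\PP^3$. They are linearly independent, since three quadrics in
$\PP^3$ always meet. Put
\[
\Delta(a_1, a_2, a_3, a_4) = \det(a_1Q_1 + a_2Q_2 + a_3Q_3 + a_4Q_4).
\]
This quartic form is non-zero by Bertini's theorem. Because $Q_i$ has rank $2$,
the degree of $\Delta$ in each $a_i$ is at most $2$.

\begin{lem} \label{pg}
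Let $c \in \CC^*$, and assume that
$g(\xi, \eta) = \xi\eta\, \Delta(c\xi, \eta, \xi\eta, 1)$ is not identically
zero. Then each component of the surface $z^2 = g(\xi, \eta)$ has $p_g = 0$.
\end{lem}
\begin{proof}
A monomial $a_1^{i_1} a_2^{i_2} a_3^{i_3} a_4^{i_4}$ of $\Delta$ gives a
monomial $\xi^k \eta^l$ with
\[
k - l = i_1 - i_2, \qquad k + l - 6 = i_3 - i_4.
\]
Since $0 \leq i_j \leq 2$, all monomials of $g$ satisfy
\begin{equation} \label{newton}
|k - 3| + |l - 3| \leq 2.
\end{equation}
If $g$ is a square, the components are rational. Otherwise, a holomorphic
2-form on a smooth projective model is anti-invariant under $z \mapsto -z$,
because the quotient is rational. So it has the form
\[
\frac{f}{z}\, \omega, \qquad f \in \CC(\xi, \eta), \quad
\omega = \frac{d\xi}{\xi} \wedge \frac{d\eta}{\eta}.
\]
Suppose $f \ne 0$. For the order $\nu$ along any curve on a smooth model of
$\CC(\xi, \eta)$, regularity on the double cover gives
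\[
\nu(f) - \tfrac{1}{2}\nu(g) + \nu(\omega) > -1.
\]
For curves in $(\CC^*)^2$ we obtain $\nu(f) \geq 0$, so $f$ is a Laurent
polynomial. For the four toric divisors with $\nu(\xi^k\eta^l) = \pm k \pm l$,
we have $\nu(\omega) = -1$, and hence $\nu(f) > \frac{1}{2}\nu(g)$. By
(\ref{newton}), every monomial $\xi^k\eta^l$ of $f$ then satisfies
\[
|k - \tfrac{3}{2}| + |l - \tfrac{3}{2}| < 1.
\]
There are no such integers $k$ and $l$.
\end{proof}

Let us consider the 3-dimensional torus
\[
T = \{ (a_1, a_2, a_3, \zeta) \in (\CC^*)^4 \ : \ \zeta^m = a_1 a_2 a_3^{r-1} \}.
\]
We put $a_4 = 1$ and define
\[
Z = \{ (a, \zeta, u) \in T \times \PP^3 \ : \
a_1Q_1(u) + a_2Q_2(u) + a_3Q_3(u) + a_4Q_4(u) = 0 \}.
\]
The $a_1, a_2, a_3$ are local coordinates on $T$, and $Q_1, Q_2, Q_3$ have no
common zero on $Z$. So $Z$ is a smooth 5-fold. All fibers of $Z \rightarrow T$
are quadric surfaces, possibly singular. Let $\iota$ be the involution
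$\zeta \mapsto -\zeta$ of $T$ and of $Z$. The quotient $T/\iota$ is a torus with
coordinates $\tau = \zeta^2/a_3$, $\xi = a_3/a_2$ and $\eta = a_2$, and we have
\begin{equation} \label{coord}
(a_1, a_2, a_3, a_4) = (\tau^r\xi, \eta, \xi\eta, 1), \qquad
\zeta^2 = \tau\xi\eta.
\end{equation}

\begin{prop} \label{quad}
If $\alpha \in H^5_{\pure}(Z)$ and $\iota^*\alpha = -\alpha$, then
$\alpha \in N^2H^5(Z)$.
\end{prop}
\begin{proof}
Let $\Omega \subset T$ be an $\iota$-stable affine dense open subset on which
$\Delta \ne 0$, and let $\tilde{\Omega} \rightarrow \Omega$ be the \'etale double
cover $w^2 = \Delta$. We lift $\iota$ so that it fixes $w$, and we denote the
involution $w \mapsto -w$ by $\epsilon$. Put $z = \zeta w$. By (\ref{coord}),
the quotient $\tilde{\Omega}/\iota\epsilon$ is an open subset of
\[
z^2 = \tau\xi\eta\, \Delta(\tau^r\xi, \eta, \xi\eta, 1).
\]
We apply Lemma \ref{pg} to the fibers of $\tau$. By Lemma \ref{small} (2), each
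component of this 3-fold is small. After shrinking $\Omega$, we may therefore
assume that
\begin{equation} \label{vanish}
H^3_{\pure}(\tilde{\Omega}/\iota\epsilon) = 0.
\end{equation}
Since $\Omega$ is isomorphic to an open subset of $\PP^3$, we also have
$H^1_{\pure}(\Omega) = H^3_{\pure}(\Omega) = 0$.
\par
The two square roots of $\Delta$ correspond to the two rulings of the quadric.
So $\tilde{Z} = Z \times_T \tilde{\Omega}$ is the fiber product of two smooth
conic bundles over $\tilde{\Omega}$. Let $h_1, h_2 \in H^2(\tilde{Z})$ be the
first Chern classes of their relative tangent bundles. The involution
$\epsilon$ exchanges them. The involution $\iota$ fixes them, because
$\tilde{Z}$ and its rulings are pulled back from $\tilde{\Omega}/\iota$. We have
$H^5(\tilde{\Omega}) = 0$, as $\tilde{\Omega}$ is an affine 3-fold. By the
Leray-Hirsch theorem, the pull-back of $\alpha$ to $\tilde{Z}$ is uniquely
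written as
\[
\beta_+ (h_1 + h_2) + \beta_- (h_1 - h_2) + \gamma\, h_1h_2, \qquad
\beta_{\pm} \in H^3(\tilde{\Omega}), \quad \gamma \in H^1(\tilde{\Omega}).
\]
This decomposition respects mixed Hodge structures, so $\beta_{\pm}$ and
$\gamma$ are pure. The classes $\beta_+$ and $\gamma$ are $\epsilon$-invariant.
They come from $\Omega$, and hence they vanish. The class $\beta_-$ changes sign
under $\epsilon$ and under $\iota$. So it comes from
$\tilde{\Omega}/\iota\epsilon$, and it vanishes by (\ref{vanish}). Therefore
$\alpha$ vanishes on $Z_{\Omega} = Z \times_T \Omega$.
\par
Now extend $\alpha$ to a smooth projective compactification $\bar{Z}$. By (A),
the extension is a sum of Gysin images from resolutions $\tilde{D}$ of the
components $D$ of $\bar{Z} \setminus Z_{\Omega}$. The components which do not
meet $Z$ contribute nothing to $\alpha$, and those of codimension $\geq 2$
contribute classes in $N^2H^5(Z)$. Any other component $D$ has dimension $4$
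and dominates a surface in $T \setminus \Omega$. Its geometric generic fiber
over this surface consists of components of a quadric, and these are rational.
So there is a dominant map $S \times \PP^2 \dashrightarrow D$ for some surface
$S$. By Lemma \ref{small} (1), we have $H^3(\tilde{D}) = N^1H^3(\tilde{D})$.
Hence the contribution of $D$ is also supported in codimension $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{curve}]
We regard $\PP^3$ as the space of effective divisors $u = t_1 + t_2 + t_3$ on
$\PP^1$. For $p \in \CC$, the product $\prod_j (t_j - p)$ is a linear form in
the coordinates of $u$. Hence
\[
Q_i(u) = q_i(t_1)\, q_i(t_2)\, q_i(t_3) \qquad (i = 1, \dots, 4)
\]
are quadratic forms of rank $2$. They have no common zero, because a divisor of
degree $3$ cannot contain four distinct points. Let $Z$ be the 5-fold
defined by them.
\par
Let $C^{\circ}$ and $E^{\circ}$ be the complements of the fibers over the branch
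points, and put $Y^{\circ} = (C^{\circ})^3 \times (E^{\circ})^2$. This is an
open subset of $Y = C^3 \times E^2$, with coordinates $(t_j, y_j)$ for
$j = 1, 2, 3$, and $(x,v)$, $(x',v')$. We define
$\varphi : Y^{\circ} \rightarrow Z$ by $u = t_1 + t_2 + t_3$ and
\begin{align*}
[a_1 : a_2 : a_3 : a_4] &= \left[ \frac{x}{Q_1(u)} : \frac{-x'}{Q_2(u)} :
\frac{1-x}{Q_3(u)} : \frac{-(1-x')}{Q_4(u)} \right], \\
\zeta &= \rho\, \frac{vv'}{1-x'} \prod_{j=1}^3 \frac{q_4(t_j)}{y_j},
\end{align*}
where $\rho$ is a constant with $\rho^m = (-1)^r$. The function $q_4/y$ is
invertible on $C^{\circ}$, also over $t = \infty$. We have $\sum a_iQ_i(u) = 0$,
and the equations of $C$ and $E$ give
\[
\zeta^m = \frac{a_1a_2(a_3a_4)^{r-1}}{a_4^m}.
\]
So $\varphi$ is well defined. It maps into the open subset $Z^{\circ} \subset Z$
on which $Q_1Q_2Q_3Q_4 \ne 0$ and $a_1Q_1 + a_3Q_3 \ne 0$. On $Z^{\circ}$ we
recover
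\[
x = \frac{a_1Q_1}{a_1Q_1 + a_3Q_3}, \qquad
x' = \frac{a_2Q_2}{a_2Q_2 + a_4Q_4}.
\]
Thus $(u, x, x')$ makes $Z^{\circ}$ an \'etale $\mu_m$-cover of
\[
\{ Q_1Q_2Q_3Q_4 \ne 0 \} \times (\PP^1 \setminus \{0, 1, \infty\})^2
= Y^{\circ} / (\mu_m^5 \rtimes S_3).
\]
An element $(\varepsilon_1, \dots, \varepsilon_5) \in \mu_m^5$ multiplies $\zeta$
by $\varepsilon_4\varepsilon_5 / (\varepsilon_1\varepsilon_2\varepsilon_3)$, and
$S_3$ fixes $\zeta$. Therefore $\varphi$ induces an isomorphism
\[
Y^{\circ}/\Lambda \cong Z^{\circ}, \qquad
\Lambda = \{ \varepsilon \in \mu_m^5 \ : \
\varepsilon_1\varepsilon_2\varepsilon_3 = \varepsilon_4\varepsilon_5 \}
\rtimes S_3,
\]
under which the involution $v \mapsto -v$ becomes $\iota$.
\par
Let $\alpha \in W(C)$. The group $\mu_m^5$ acts on the two summands of
$W(C)_{\CC}$ by
$(\varepsilon_1\varepsilon_2\varepsilon_3/(\varepsilon_4\varepsilon_5))^{\pm 1}$.
By the sign rule for classes of odd degree, permutations of the factors of
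$C^3$ fix the alternating tensors in $H^1(C)^{\otimes 3}$. So $\alpha$ is
$\Lambda$-invariant, and it changes sign under $v \mapsto -v$. The maps
$H^1_c(C^{\circ}) \rightarrow H^1(C)$ and $H^1_c(E^{\circ}) \rightarrow H^1(E)$
are surjective, so $\alpha$ lifts to $H^5_c(Y^{\circ})$. After averaging, the
lift has the same symmetries as $\alpha$. It is then equal to $\varphi^*\beta$
for a class $\beta \in H^5_c(Z^{\circ})$ with $\iota^*\beta = -\beta$.
\par
The image of $\beta$ in $H^5(Z)$ is pure, so it lies in $N^2H^5(Z)$ by
Proposition \ref{quad}. We restrict it to $Z^{\circ}$ and pull it back by the
finite map $\varphi$. This shows that
$\alpha|_{Y^{\circ}} \in N^2H^5(Y^{\circ})$. By (A), we can write
$\alpha = \alpha' + \alpha''$, where $\alpha' \in N^2H^5(Y)$ and $\alpha''$ is a
sum of Gysin images from the components of $Y \setminus Y^{\circ}$. Each of
these components is a fiber of a projection to one of the five curves. So the
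K\"unneth projector $\pi$ onto
$H^1(C)^{\otimes 3} \otimes H^1(E)^{\otimes 2}$ kills $\alpha''$. This projector
is algebraic, and by Lemma \ref{crit} we obtain
$\alpha = \pi(\alpha') \in N^2H^5(Y)$.
\end{proof}

This completes the proofs of Theorems \ref{six} and \ref{main}.

\end{document}
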